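\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Rre}{Re}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dv}{div}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{The $\bar\partial$-Neumann Heat Equation in $L^q$ on Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

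\begin{abstract}
Let $\Om\subset\C^n$ be a smooth, bounded, pseudoconvex domain and $\Box$ the $\dbar$-Neumann Laplacian on $(0,n-1)$-forms. Without any finite type hypothesis, we show that $e^{-s\Box}$ is an analytic semigroup on $L^q$ for $1<q<\infty$. We prove that $N=\Box^{-1}$ is always bounded on $L^q(\Om,\delta^{q-2})$, where $\delta$ is the distance to the boundary. It is bounded on unweighted $L^q$ for $q$ near $2$, and for all $q$ if $N$ is compact or the Diederich--Forn{\ae}ss index is at least $1/2$. The threshold $1/2$ is sharp, and $L^q$ boundedness fails in the degrees $1,\dots,n-2$.
\end{abstract}

\keywords{heat semigroup, $\bar\partial$-Neumann operator, $L^q$ estimates, infinite type, Diederich--Forn{\ae}ss index, worm domain}
\subjclass[2020]{32W05 (Primary), 32W30, 32T20}

\maketitle

\section{Introduction}

Let $\Om\subset\C^n$, $n\geq2$, be a bounded pseudoconvex domain with $C^\infty$ boundary, and let $\delta$ be the distance to $b\Om$. Let $\Box=\dbar\dbar^*+\dbar^*\dbar$ act on $(0,n-1)$-forms, and set $N=\Box^{-1}$. When $n=2$, this is the usual $\dbar$-Neumann problem for $(0,1)$-forms. We study the heat equation
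\begin{equation}\label{eq:heat}
\begin{cases}\dfrac{\p u}{\p s}+\Box u=0\vspace*{.08in}\\ u(0,\cdot)=f.\end{cases}
\end{equation}
For $f\in L^2$, the spectral theorem gives the solution $u=e^{-s\Box}f$. The boundary conditions are not elliptic, and in general there is no subelliptic estimate, so the standard routes from $L^2$ to $L^q$ are unavailable. Our main result is that pseudoconvexity alone is enough.

\begin{thm}\label{thm:heat}
Let $1<q<\infty$, and let $\|\cdot\|$ be the norm of $L^q(\Om)$ or of $L^q(\Om,\delta^{q-2})$. Then $e^{-s\Box}$ extends to an analytic semigroup on that space. There is a constant $C$ so that for $s>0$,
\[
\|e^{-s\Box}f\|+s\|\Box e^{-s\Box}f\|\leq Ce^{Cs}\|f\|.
\]
If $q\leq2$, then also $s^{1/2}\|\dbar^*e^{-s\Box}f\|\leq Ce^{Cs}\|f\|$.
\end{thm}

The long time behavior depends on the global geometry of $b\Om$. The \emph{Diederich--Forn{\ae}ss index} $\eta$ of $\Om$ is the supremum of the $\eta'\in(0,1)$ so that $-(-r)^{\eta'}$ is plurisubharmonic for some smooth defining function $r$. It is always positive \cite{DF77a}. Write $q'=q/(q-1)$.

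\begin{thm}\label{thm:decay}
In Theorem \ref{thm:heat}, the factor $e^{Cs}$ can be replaced by $e^{-cs}$ for some $c>0$ in each of the following cases:
\begin{enumerate}
\item the space is $L^q(\Om,\delta^{q-2})$;
\item the space is $L^q(\Om)$ and $\min\{q,q'\}>2-\frac{\eta}{1-\eta}$;
\item the space is $L^q(\Om)$ and $N$ is compact on $L^2$.
\end{enumerate}
\end{thm}

Case (a) covers every $\Om$ and every $q$. Case (b) covers an interval around $q=2$ on every $\Om$, and it covers all $q$ when $\eta\geq\frac12$.

\subsection{$L^q$ estimates and finite type}
$L^q$ estimates for the $\dbar$-Neumann operator have come mainly from parametrices. Greiner and Stein \cite{GS77} and Beals, Greiner, and Stanton \cite{BGS87} treat strongly pseudoconvex domains, where Beals and Stanton \cite{BS87} also analyze \eqref{eq:heat}. Chang, Nagel, and Stein \cite{CNS92} treat domains of finite type in $\C^2$. Koenig \cite{Koe04} extends their work to finite type domains in $\C^n$ under a comparability condition on the Levi eigenvalues. All of these constructions depend on the size functions of a finite type boundary.

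The $L^2$-Sobolev theory reaches much further. $N$ and $\dbar^*N$ preserve every space $W^{m,2}$ if $N$ is compact (Kohn and Nirenberg \cite{KN65}), or if $\Om$ has a defining function that is plurisubharmonic on $b\Om$ (Boas and Straube \cite{BS91}). See \cite{Str10}. \c{S}ahuto\u{g}lu and Zeytuncu \cite{SZ21} point out that it is open whether compactness implies that the $\dbar$-Neumann operator is bounded on $L^q$. We settle this question in every degree.

\subsection{Weighted heat equations in $\C$}
On a polynomial model $\{\Imm z_2>p(z_1)\}$, a partial Fourier transform leads to the operators $\Box_{\tau p}=\bar Z_{\tau p}\bar Z_{\tau p}^*$, where $\bar Z_{\tau p}=\frac{\p}{\p\bar z}+\tau\frac{\p p}{\p\bar z}$ and $\tau>0$. Christ \cite{Ch91} estimates $\Box_{\tau p}^{-1}$. Berndtsson \cite{Ber96} regards $\Box_{\tau p}$ as a magnetic Schr\"odinger operator and applies Kato's inequality. Raich \cite{Ra06} estimates the heat kernel of $\Box_{\tau p}$ and recovers the inverse by integrating in $s$.

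One step of \cite{Ra06} is the starting point of this paper. The electric potential of $\Box_{\tau p}$ is nonnegative, so the Feynman--Kac--It\^o formula bounds its heat kernel by $\frac1{\pi s}e^{-|z-w|^2/s}$. This bound does not involve $p$, which suggests that finite type is irrelevant to $L^q$ boundedness. On a general domain there is no Fourier transform, and we need another way to use the sign of the potential.

\subsection{Discussion of Theorems \ref{thm:heat} and \ref{thm:decay}}
Integrating in $s$ gives estimates for $N$ and for the canonical solution operator $\dbar^*N$.

\begin{cor}\label{cor:N}
In each case of Theorem \ref{thm:decay}, $N$ is bounded, and so is $\dbar^*N$ if $q\leq2$. Suppose that $N$ is compact on $L^2$, or that $\Om$ has a defining function that is plurisubharmonic on $b\Om$. Then for all $m\geq0$, $N$ is bounded on the Bessel potential space $W^{m,q}(\Om)$ for $1<q<\infty$, and $\dbar^*N$ is bounded on $W^{m,q}(\Om)$ for $1<q\leq2$.
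\end{cor}

The restriction to $q\leq2$ for $\dbar^*N$ is expected from the work of Forn{\ae}ss and Sibony \cite{FS91,FS93}, who show that $L^q$ estimates for $\dbar$ can fail when $q>2$. Two examples show that the other restrictions are needed. The first is the worm domain \cite{DF77b},
\[
\Om_a=\big\{(z,w):|w-e^{i\log|z|^2}|^2+\varphi(\log|z|^2)<1\big\},
\]
where $\varphi\geq0$ is smooth, even, convex, and vanishes exactly on $[-a,a]$.

\begin{thm}\label{thm:worm}
$N$ is bounded on $L^q(\Om_a)$, $1<q<\infty$, if and only if $|1-\frac2q|<\frac{\pi}{2a}$.
\end{thm}

Liu \cite{Liu19} shows that $\Om_a$ has index $\pi/(\pi+2a)$. Thus the threshold $\eta\geq\frac12$ cannot be lowered.

\begin{thm}\label{thm:lower}
Let $1\leq k\leq n-2$. There is a smooth bounded domain in $\C^n$ with a plurisubharmonic defining function whose $\dbar$-Neumann operator $N_k$ on $(0,k)$-forms is compact on $L^2$, while $N_k$ and all $e^{-s\Box_k}$, $s>0$, are unbounded on $L^q$ for every $q\neq2$.
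\end{thm}

In degree $n$ the $\dbar$-Neumann problem is the Dirichlet problem. Compactness of $N_k$ therefore implies its $L^q$ boundedness exactly when $k\geq n-1$.

The proofs of Theorems \ref{thm:heat} and \ref{thm:decay} use no parametrix. A $(0,n-1)$-form has a single tangential component $g$. As in \cite{GS77,CNS92}, the remaining components solve a Dirichlet problem. We test the equation for $g$ against a weighted multiple of $|g|^{q-2}g$. The difficult term is the trace of the Levi form times the derivative of $g$ in the missing tangential direction, and it corresponds to the potential of $\Box_{\tau p}$. The second boundary condition makes $g$ nearly holomorphic in the complex normal direction. We can therefore replace that derivative by an outward normal derivative of $|g|^q$, and pseudoconvexity then gives the term a favorable sign.

For Theorem \ref{thm:decay}, we also need the zeroth order term exactly at points where the Levi form vanishes. There $b\Om$ is Levi-flat to third order, and the problem becomes an ordinary heat equation along the leaves. Diederich--Forn{\ae}ss functions supply positive supersolutions. They are used as $L^2$ weights by Berndtsson and Charpentier \cite{BC00}, and the boundary inequality in the proof of Lemma \ref{lem:DF} is a form of those in \cite{AY21,Liu19}.

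\section{Notation and Definitions}

\subsection{Notation for forms}
Let $\p_j=\p/\p z_j$ and $\Delta=\sum\p_j\dbar_j$. The real gradient and divergence are $\nabla$ and $\nabla\cdot$. Fix a smooth defining function $\rho$ with $\sum|\p_j\rho|^2=1$ on $b\Om$. From now on, $\delta=-\rho$, which changes the norms only by bounded factors. The constants in $\les$, $\sim$, and $O(\cdot)$ may depend on $\Om$, $q$, and the weights, but not on the spectral parameter $\lam$. Set $\la\lam\ra=1+|\lam|$.

We identify the $(0,n-1)$-form $\sum(-1)^{j-1}U_j\,d\bar z_1\wedge\dots\wedge\widehat{d\bar z_j}\wedge\dots\wedge d\bar z_n$ with the $(1,0)$-form $U=\sum U_j\,dz_j$. Up to sign, $\dbar^*$ becomes $\p$ and $\dbar$ becomes the formal adjoint $\p^*$. Let $\dv U=\sum\dbar_jU_j=-\p^*U$. If $U\in C^2(\bar\Om)\cap\Dom\Box$, then $\Box U=(\p^*\p+\p\p^*)U=-\Delta U$ and
\begin{equation}\label{eq:bc}
U\wedge\p\rho=0\quad\text{and}\quad\dv U=0\qquad\text{on }b\Om.
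\end{equation}
Let $Q$ be the Hermitian form of $\Box$, and write $Q(u)=Q(u,u)$. In every positive degree, the Morrey--Kohn--H\"ormander estimate \cite{Str10} gives
\begin{equation}\label{eq:MKH}
\|u\|_{L^2}^2+\sum_j\|\dbar_ju\|_{L^2}^2\les Q(u),\qquad u\in\Dom Q.
\end{equation}

\subsection{The tangential operators}
We extend $\p\rho$ from $b\Om$ so that it is nearly holomorphic in the normal direction. The field $\bar\nu_0=\sum(\p_j\rho)\dbar_j$ satisfies $\bar\nu_0\rho=1$ on $b\Om$. We can therefore choose smooth $a_j$ and then $b_j$ so that $\omega^0_j=\p_j\rho+a_j\rho+b_j\rho^2$ satisfies $\bar\nu_0\omega_j^0=O(\rho^2)$. On a collar of $b\Om$, define
\[
\omega=\frac{\sum\omega_j^0\,dz_j}{|\omega^0|},\qquad \nu=\sum\bar\omega_j\p_j,\qquad L_j=\p_j-\omega_j\nu=\sum_k\Pi_{jk}\p_k.
\]
Here $\Pi=I-(\omega_j\bar\omega_k)$ is the orthogonal projection onto $\omega^\perp$. We have $\sum\bar\omega_jL_j=0$ on the collar, and
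\begin{equation}\label{eq:omega}
\omega=\p\rho,\qquad L_j\rho=0,\qquad \Pi\,\bar\nu\omega=0\qquad\text{on }b\Om.
\end{equation}
Let $X_1,\dots,X_{2n}$ be the real and imaginary parts of the $L_j$, and let $|\nabla_bg|^2=\sum|X_ig|^2$. These fields are tangent to $b\Om$, so $X_i\log\delta$ is smooth up to the boundary. Define
\[
T=\sum_{j,k}\Pi_{jk}\p_k\dbar_j,\qquad Z=\sum_kZ_k\p_k,\qquad Z_k=-\delta^2\sum_j\dbar_j(\delta^{-2}\Pi_{jk}).
\]
$T$ is a real operator, and
\begin{equation}\label{eq:Zsplit}
Z=\mu\nu+\sum Z_kL_k,\qquad\mu=\sum\omega_kZ_k.
\end{equation}
On $b\Om$, $\ell=T\rho\geq0$ is the trace of the Levi form. Let $K=\{x\in b\Om:\ell(x)=0\}$, the set where the whole Levi form vanishes.

We use the sesquilinear forms
\[
\E(G,\Psi)=\int_\Om\sum L_jG\,\overline{L_j\Psi}\,\delta^{-2},\qquad
\E_0(G,\Psi)=\int_\Om\sum X_iG\,\overline{X_i\Psi}\,\delta^{-2}.
\]
Since $\sum L_jG\,\overline{L_j\Psi}=\sum L_jG\,\dbar_j\bar\Psi$, the differential operator associated to $\E$ in $L^2(\delta^{-2})$ is $-T+Z$. Averaging with its conjugate, the operator associated to $\E_0$ is $\mathcal L=-T+\frac12(Z+\bar Z)=\sum X_i^*X_i$. In particular,
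\begin{equation}\label{eq:EE0}
\E(G,\Psi)=\E_0(G,\Psi)+\frac12\int_\Om(Z-\bar Z)G\;\bar\Psi\,\delta^{-2}.
\end{equation}
For the functions to which we apply these formulas, tangency makes the flux through $\{\delta=\ep\}$ of size $O(\ep)$, so there are no boundary terms.

A \emph{weight of order} $\sigma\in\R$ is a function $f=\delta^\sigma e^\phi$ with $\phi\in C^\infty(\bar\Om)$ real. Because the $X_i$ are tangent, $\Lambda[f]=\mathcal Lf/f$ is smooth up to $b\Om$, and its boundary values depend only on $\sigma$ and $\phi|_{b\Om}$.

\begin{defn}
A number $\sigma$ is \emph{admissible} if some weight $f$ of order $\sigma$ has $\Lambda[f]>0$ on $K$. Let $q\geq2$ and $0\leq\kappa\leq q-2$. The pair $(q,\kappa)$ is \emph{admissible} if there are admissible $\sigma_1,\sigma_2$ with
\begin{equation}\label{eq:kappa}
\kappa=q-2-(q-1)\sigma_1+\sigma_2.
\end{equation}
\end{defn}

\section{The Resolvent on $L^2$ and the Dirichlet Problem}

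$N$ need not preserve smoothness, but a large multiple of the identity restores any fixed amount of it.

\begin{lem}\label{lem:reg}
If $\lam$ is real and large, then $(\Box+\lam)^{-1}$ maps $C_c^\infty(\Om)$ into $C^2(\bar\Om)$.
\end{lem}

\begin{proof}
We use the elliptic regularization of \cite{KN65}. In this proof, $\|\cdot\|_m$ is the norm of $W^{m,2}$. Let $Q_\ep(u,v)=Q(u,v)+\ep(\nabla u,\nabla v)$ on $W^{1,2}\cap\Dom\dbar^*$. The solution $u$ of $Q_\ep(u,v)+\lam(u,v)=(f,v)$ is smooth on $\bar\Om$.

Let $A$ be a localized tangential derivative of order $j$, acting componentwise in a special boundary frame, or a localized interior derivative. The commutator identity $Q_\ep(Au)=\Rre Q_\ep(u,A^*Au)+O(\|u\|_j^2)$ of \cite{KN65} (see also \cite[\S2.4]{FK72}) gives
\[
Q(Au)+\lam\|Au\|_0^2\leq C(\|f\|_j^2+\|u\|_j^2),
\]
with $C$ independent of $\lam$ and $\ep$. The boundary is noncharacteristic for $\dbar\oplus\dbar^*$, so $Q$ and tangential derivatives control one normal derivative. The interior equation controls the higher normal derivatives. Hence
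\[
\|u\|_m^2\leq C\lam^{-1}\|u\|_m^2+C_\lam\big(\|f\|_m^2+\|u\|_{m-1}^2\big).
\]
For large $\lam$, induction bounds $\|u\|_{n+3}$ uniformly in $\ep$. Let $\ep\to0$ and apply the Sobolev embedding theorem.
\end{proof}

\begin{lem}\label{lem:dir}
Let $1<q<\infty$ and $-1<\kappa<q-1$, and let $\|\cdot\|$ be the norm of $L^q(\Om,\delta^\kappa)$. Suppose that $\Rre\lam\geq0$, that $v\in C^1(\bar\Om)$ vanishes on $b\Om$, and that $(\lam-\Delta)v=\phi_0+\nabla\cdot\phi_1+\phi_2$ with bounded $\phi_i$. Then
\[
\la\lam\ra^{1/2}\|v\|+\|\nabla v\|+\|v/\delta\|\les\la\lam\ra^{-1/2}\|\phi_0\|+\|\phi_1\|+\|\delta\phi_2\|.
\]
\end{lem}

\begin{proof}
On $L^q(\Om,\delta^\kappa)$, the Dirichlet realization $A$ of $-\Delta$ is invertible and has a bounded $H^\infty$-calculus of angle zero. Its domain consists of the functions in $W^{2,q}(\Om,\delta^\kappa)$ with zero trace \cite[Theorem 1.1 and \S6]{LV20}. Since $\delta^\kappa$ is an $A_q$ weight, complex interpolation and Hardy's inequality give $\|v/\delta\|\les\|\nabla v\|\les\|A^{1/2}v\|$. The dual space is of the same kind, so
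\[
\|A^{-1/2}(\nabla\cdot\phi_1+\phi_2)\|\les\|\phi_1\|+\|\delta\phi_2\|.
\]
Now use $\|A^\alpha(\lam+A)^{-1}\|\les\la\lam\ra^{\alpha-1}$ for $\alpha=0,\frac12,1$.
\end{proof}

\section{Properties of the Tangential Operators}

Given $x\in K$, we write $O_j$ for a smooth function that is $O(|z-x|^j)$. If such a function vanishes on $b\Om$, then its quotient by $\rho$ is $O_{j-1}$.

\begin{lem}\label{lem:flat}
If $x\in K$, then near $x$ there are a holomorphic function $w$ and a defining function $\tilde\rho$ with $\tilde\rho=2\Rre w+O_4$. For any such pair, $\omega$ is a multiple of a form $\theta=dw+O_3$.
\end{lem}

\begin{proof}
Choose holomorphic coordinates $(\zeta,w)$ centered at $x$ that are normal to third order. This means that $b\Om=\{2\Rre w=\Phi(\zeta,\Imm w)\}$, and every monomial in the cubic Taylor polynomial of $\Phi$ is divisible by some $\zeta_a\bar\zeta_b$. The Levi matrix is $-\Phi_{\zeta_a\bar\zeta_b}+O_2$. It is semidefinite and vanishes at $x$, so its linear part vanishes too. Thus $\Phi=O_4$.

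Given any pair as in the statement, complete $w$ to coordinates $(\zeta,w)$ and write $\omega$ as a multiple of $\theta=dw+\sum\beta_a\,d\zeta_a$. The change of frame is holomorphic, so $\bar\nu_0\beta_a=O(\rho^2)$. Expand $\beta_a=\beta^0+\beta^1\rho+\beta^2\rho^2+O(\rho^3)$, where the $\beta^i$ are functions on $b\Om$. By \eqref{eq:omega}, $\beta^0=O_3$. The differential equation then gives $\beta^1=O_2$ and $\beta^2=O_1$.
\end{proof}

The next lemma is the reason for the weight $\delta^{-2}$ in $\E$.

\begin{lem}\label{lem:Z}
$Z$ is smooth up to $b\Om$, and $\mu=\ell$ on $b\Om$. If $x\in K$, then $Z(x)=0$ and $\mu=O_2$. If a weight of order $\sigma$ is written near $x$ as $f=(-\tilde\rho)^\sigma e^{-\phi}$, with $\tilde\rho$ as in Lemma \ref{lem:flat}, then
\begin{equation}\label{eq:Lambda}
\Lambda[f](x)=T\phi(x)-\sum|L_j\phi(x)|^2.
\end{equation}
\end{lem}

\begin{proof}
Write $L_j\rho=\rho t_j$, so $\sum\bar\omega_jt_j=0$. Since $\sum_j\Pi_{jk}\dbar_j=\bar L_k$, we have $Z_k=-\sum_j\dbar_j\Pi_{jk}+2\bar t_k$, which is smooth. On $b\Om$,
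\[
\mu=-\sum_{j,k}(\p_k\rho)\,\dbar_j\Pi_{jk}=T\rho-\sum_j\dbar_j(\rho t_j)=\ell-\sum_j\bar\omega_jt_j=\ell.
\]

Let $x\in K$, and set $B=|\theta|^2I-(\theta_j\bar\theta_k)$ and $\chi=(\tilde\rho/\rho)^2|\theta|^{-2}$. Then $\delta^{-2}\Pi=\tilde\rho^{-2}\chi B$, so
\begin{equation}\label{eq:Zk}
Z_k=-|\theta|^{-2}\sum_j\dbar_jB_{jk}+2\frac{\bar L_k\tilde\rho}{\tilde\rho}-\bar L_k\log\chi.
\end{equation}
If $\theta$ were equal to $dw$, then
\[
\sum_j\dbar_jB_{jk}=\sum_l\p_lw\,\overline{\p_k\p_lw}-\sum_j\p_jw\,\overline{\p_j\p_kw}=0.
\]
The first term of \eqref{eq:Zk} is therefore $O_2$. The second is $O_2$ because $L_k\tilde\rho$ is $O_3$ and vanishes on $b\Om$. On $b\Om$ we have $\tilde\rho/\rho=|\p\tilde\rho|$, so $\chi=1+O_3$ there, and the third term vanishes at $x$. The third term contributes nothing to $\mu$ since $\sum\omega_k\bar L_k=0$. Thus $Z(x)=0$ and $\mu=O_2$.

Finally, approach $x$ along the inner normal. By \eqref{eq:Zsplit}, $Z\log f\to0$. Also, $L_j\tilde\rho/\tilde\rho\to0$ and $T\tilde\rho/\tilde\rho\to0$. The identity $-Tf/f=-T\log f-\sum|L_j\log f|^2$ now gives \eqref{eq:Lambda}.
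\end{proof}

\begin{lem}\label{lem:DF}
Every $\sigma$ with $0\leq\sigma<\frac{\eta}{1-\eta}$ is admissible.
\end{lem}

\begin{proof}
Choose $r$ and $\eta'$ so that $-(-r)^{\eta'}$ is plurisubharmonic and $\sigma<\sigma'=\frac{\eta'}{1-\eta'}$. If $\Phi=-\log(-r)$, then $\p\dbar\Phi(\xi,\bar\xi)\geq\eta'|\xi\Phi|^2$ for all $(1,0)$-vectors $\xi$. Near $x\in K$, write $\Phi=-\log(-\tilde\rho)+\psi$. Take $\xi=L_j+b\tilde\rho\,\nu/(\nu\tilde\rho)$ with $b\in\C$, and approach $x$ along the inner normal. In the limit,
\[
|b|^2+\p\dbar\psi(L_j,\bar L_j)\geq\eta'|L_j\psi-b|^2.
\]
Set $b=-\sigma'L_j\psi(x)$ and sum over $j$. This gives $T\psi\geq\sigma'\sum|L_j\psi|^2$ at $x$.

Let $f=(-r)^\sigma e^{-\ep|z|^2}$, so that $\phi=\sigma\psi+\ep|z|^2$ in \eqref{eq:Lambda}. We have $T|z|^2=n-1$ and $\sum|L_j\phi|^2\leq\sigma\sigma'\sum|L_j\psi|^2+C\ep^2$, with $C$ independent of $x$. Thus $\Lambda[f](x)\geq(n-1)\ep-C\ep^2$, which is positive for small $\ep$.
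\end{proof}

\section{A Priori Estimates in $L^q$}

In this section, $q\geq2$, $0\leq\kappa\leq q-2$, and $\|\cdot\|$ is the norm of $L^q(\Om,\delta^\kappa)$.

\subsection{The basic estimate}
For $g\in C^2(\bar\Om)$ supported in the collar, set
\[
\D=\int_\Om|g|^{q-2}\big(|\nabla_bg|^2+|g|^2\big)\,\delta^\kappa.
\]

\begin{prop}\label{prop:basic}
There are a weight $\Theta$ of order $\kappa$ and constants $c,C>0$ so that, with $\Psi=\delta\Theta|g|^{q-2}g$,
\[
\Rre\E(\delta g,\Psi)\geq c\D-C\|g\|^{q-1}\|\dv(g\omega)\|-C\|g\|^q.
\]
If $(q,\kappa)$ is admissible, then $\Theta$ can be chosen so that the last term is $C\|\delta g\|^q$ instead.
\end{prop}

\begin{proof}
Let $f_1,f_2$ be weights whose orders satisfy \eqref{eq:kappa}. Set $\Theta=\delta^{q-2}f_1^{1-q}f_2$ and $H=\delta g/f_1$, so that $\Psi=f_2|H|^{q-2}H$. We estimate the two terms of \eqref{eq:EE0} separately.

For a real vector field $X$, the product rule gives the Picone type inequality
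\[
\Rre\big[X(f_1H)\overline{X\Psi}\big]\geq f_1f_2|H|^{q-2}|XH|^2+\frac1{q'}Xf_1\,X(f_2|H|^q)+\frac1qXf_2\,X(f_1|H|^q).
\]
Let $P=\sum|X_ig+gX_i\log(\delta/f_1)|^2$. Summing over the $X_i$ and integrating by parts,
\begin{equation}\label{eq:sym}
\Rre\E_0(\delta g,\Psi)\geq\int_\Om\Big(|g|^{q-2}P+\Big(\frac{\Lambda[f_1]}{q'}+\frac{\Lambda[f_2]}q\Big)|g|^q\Big)\Theta.
\end{equation}

The function $(Z-\bar Z)\delta$ is purely imaginary, and it is $O(\delta)$ by Lemma \ref{lem:Z}. The real part of the second term of \eqref{eq:EE0} is therefore
\[
I=\frac12\Rre\int_\Om(Z-\bar Z)g\;\bar g\,|g|^{q-2}\Theta.
\]
Let $Y$ be the real vector field $\mu\nu+\bar\mu\bar\nu$. By \eqref{eq:Zsplit},
\[
Z-\bar Z=Y+\sum(Z_kL_k-\bar Z_k\bar L_k)-2\bar\mu\bar\nu.
\]
Since $\bar\nu g=\dv(g\omega)+O(|g|)$ and $|\nabla_bg|\les P^{1/2}+|g|$, we obtain
\begin{equation}\label{eq:drift}
I\geq\int_\Om\Big(\frac1{2q}Y(|g|^q)-\frac12|g|^{q-2}P-C|Z||g|^q-C|g|^{q-1}|\dv(g\omega)|\Big)\Theta,
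\end{equation}
where $C$ does not depend on $f_2$.

Now we use the sign of the Levi form. On $b\Om$, $Y\rho=2\ell\geq0$. Extend $\ell$ to be constant along normals, and write $Y\rho=2\ell+\delta b$. Both $Y\rho$ and $\ell$ are $O_2$ at points of $K$, so $b=0$ on $K$. Write $\Theta=\delta^\kappa e^\psi$ and apply the divergence theorem. The boundary term is nonnegative if $\kappa=0$ and zero if $\kappa>0$. Hence
\begin{align}
\int_\Om Y(|g|^q)\Theta&\geq\int_\Om\Big(\kappa\frac{Y\rho}{\delta}-\nabla\cdot Y-Y\psi\Big)|g|^q\Theta\nonumber\\
&\geq\int_\Om(\kappa b-\nabla\cdot Y-Y\psi)|g|^q\Theta.\label{eq:sign}
\end{align}
Combining \eqref{eq:sym}--\eqref{eq:sign},
\[
\Rre\E(\delta g,\Psi)\geq\int_\Om\Big(\frac12|g|^{q-2}P+\mathcal B|g|^q-C|g|^{q-1}|\dv(g\omega)|\Big)\Theta,
\]
where
\[
\mathcal B=\frac{\Lambda[f_1]}{q'}+\frac{\Lambda[f_2]}q+\frac{\kappa b-\nabla\cdot Y-Y\psi}{2q}-C|Z|.
\]
$\mathcal B$ is continuous up to $b\Om$, and the first claim follows.

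If $(q,\kappa)$ is admissible, take $\Lambda[f_1]$ and $\Lambda[f_2]$ positive on $K$. The other terms of $\mathcal B$ vanish on $K$ by Lemma \ref{lem:Z}, so $\mathcal B>0$ on $K$. Replacing $f_2$ by $f_2e^{M\delta}$ adds exactly $M\ell/q$ to the boundary values of $\mathcal B$. Since $\ell>0$ off $K$, we can fix $M$ so that $\mathcal B>0$ on all of $b\Om$. Then $\mathcal B\geq c-C\delta^q$, which proves the second claim.
\end{proof}

\subsection{Estimates for the full system}

\begin{prop}\label{prop:apriori}
Let $U\in C^2(\bar\Om)\cap\Dom\Box$ and $\Rre\lam\geq0$. Suppose that $(\Box+\lam)U=F+\p^*F_1$, where $F_1\in C_c^\infty(\Om)$ is a $(2,0)$-form. Let $E=\la\lam\ra^{-1/2}\|F\|+\|F_1\|$. Then
\begin{equation}\label{eq:A}
\la\lam\ra^{1/2}\|U\|+\|\delta^{-1}U\wedge\p\rho\|\les E+\|U\|.
\end{equation}
If $(q,\kappa)$ is admissible and $F_1=0$, then
\begin{equation}\label{eq:B}
\|U\|\les\|F\|+\|\delta U\|.
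\end{equation}
\end{prop}

\begin{proof}
For $\chi\in C_c^\infty(\Om)$, Lemma \ref{lem:dir} gives $\la\lam\ra^{1/2}\|\chi U\|+\|\nabla(\chi U)\|\les E+\|\delta U\|$. This controls $U$ in the interior, as well as the error made by cutting $U$ off. We may therefore assume that $U$ and $F_1$ are supported in a fixed smaller collar.

Write $U=g\omega+V$ with $V=\Pi U$, and let $h=\dv U$. By \eqref{eq:bc}, $h$ and $V$ vanish on $b\Om$. They satisfy
\[
(\lam-\Delta)h=\dv F,\qquad(\lam-\Delta)V=\Pi(F+\p^*F_1)-[\Delta,\Pi]U.
\]
The commutator has order one, so Lemma \ref{lem:dir} gives
\begin{equation}\label{eq:hV}
\|h\|+\|\nabla h\|\les\|F\|,\qquad\la\lam\ra^{1/2}\|V\|+\|\nabla V\|+\|V/\delta\|\les E+\|U\|.
\end{equation}
In particular, $\|\dv(g\omega)\|\les\|F\|+\|\nabla V\|$. Also, $|U\wedge\p\rho|\les|V|+\delta|g|$, which bounds the second term of \eqref{eq:A}.

Let $\Theta$ and $\Psi$ be as in Proposition \ref{prop:basic}. We pair the equation $\p^*\p U+\lam U=F+\p h+\p^*F_1$ with $\Phi=\Psi\omega/\delta=\Theta|g|^{q-2}g\,\omega$. This form belongs to $C(\bar\Om)\cap W^{1,1}$, and $\Phi\wedge\p\rho=0$ on $b\Om$. Thus there is no boundary term, and
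\[
(\p U,\p\Phi)+\lam\int_\Om|g|^q\Theta=(F+\p h,\Phi)+(F_1,\p\Phi).
\]
The form $\omega/\delta+\p\log\delta$ is smooth up to $b\Om$, so $\p(\omega/\delta)$ is bounded. Consequently,
\[
\p U=\delta^{-1}\p(\delta g)\wedge\omega+O(\delta|g|)+\p V,\qquad\p\Phi=\delta^{-1}\p\Psi\wedge\omega+O(|\Psi|).
\]
The inner product of the two leading terms is $\E(\delta g,\Psi)$. We have $|L_j(\delta g)|\les\delta(|\nabla_bg|+|g|)$ and $|L_j\Psi|\les\delta^{1+\kappa}|g|^{q-2}(|\nabla_bg|+|g|)$. Therefore $|\E(\delta g,\Psi)|\les\D$, and by H\"older's inequality,
\begin{multline}\label{eq:energy}
\Big|\E(\delta g,\Psi)+\lam\int_\Om|g|^q\Theta\Big|\\
\les\|F\|\|g\|^{q-1}+\big(\|F_1\|+\|\nabla V\|+\|\delta g\|\big)\|g\|^{\frac q2-1}\D^{\frac12}.
\end{multline}
Take the real part, use Proposition \ref{prop:basic} and \eqref{eq:hV}, and absorb $\D^{1/2}$. This gives
\[
\D\les\|F\|\|g\|^{q-1}+(E+\|U\|)^2\|g\|^{q-2}.
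\]
By \eqref{eq:energy}, $|\lam|\|g\|^q$ satisfies the same bound. Since $\|F\|\leq\la\lam\ra^{1/2}E$, we get $\la\lam\ra^{1/2}\|g\|\les E+\|U\|$. This proves \eqref{eq:A}.

Now let $(q,\kappa)$ be admissible and $F_1=0$. We have $\|g\|^q\leq\D$, so \eqref{eq:energy} and the second part of Proposition \ref{prop:basic} give
\begin{equation}\label{eq:Dbound}
\D^{1/q}\les\|F\|+\|\nabla V\|+\|\delta U\|.
\end{equation}
It suffices to show that for every $\ep>0$,
\begin{equation}\label{eq:Vfine}
\|\nabla V\|\leq\ep\D^{1/q}+C_\ep\big(\|F\|+\|\delta U\|\big).
\end{equation}
Indeed, $\|U\|\les\D^{1/q}+\|\nabla V\|$, so \eqref{eq:Dbound} and \eqref{eq:Vfine} imply \eqref{eq:B}.

Write the equation for $V$ as $(\lam-\Delta)V=\Pi F+\Pi\Delta(g\omega)-[\Delta,\Pi]V$, where
\[
\Pi\Delta(g\omega)=\sum_j\big(\p_jg\,\Pi\dbar_j\omega+\dbar_jg\,\Pi\p_j\omega\big)+g\,\Pi\Delta\omega.
\]
Substitute $\p_j=L_j+\omega_j\nu$. The coefficient of $\nu g$ is $\Pi\bar\nu\omega$, which is $O(\delta)$ by \eqref{eq:omega}. Also, $\bar\nu g=h-\dv V+O(|g|)$. Hence, with smooth coefficients $b_i$,
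\begin{equation}\label{eq:Veq}
(\lam-\Delta)V=O(|F|+|h|)+O(|U|)+\nabla\cdot O(|V|+\delta|g|)+\sum b_iX_ig.
\end{equation}

Cut off $b_i$ and $X=X_i$ outside the smaller collar. The flow $e^{tX}$, $0<t\leq1$, preserves $\bar\Om$ and changes $\delta$ and volume by bounded factors. If $\Gamma(a)=|a|^{q/2-1}a$, then $|a-a'|^q\les|\Gamma(a)-\Gamma(a')|^2$. Therefore
\[
\|g\circ e^{tX}-g\|^q\les t^2\int_\Om|X\Gamma(g)|^2\delta^\kappa\les t^2\D.
\]
Let $g_t=\frac1t\int_0^tg\circ e^{t'X}\,dt'$. Then $\|g-g_t\|\les t^{2/q}\D^{1/q}$ and
\[
Xg=X(g-g_t)+t^{-1}(g\circ e^{tX}-g).
\]
Apply Lemma \ref{lem:dir} to \eqref{eq:Veq}, placing the difference quotients and $O(|U|)$ in $\phi_2$. We obtain
\[
\|\nabla V\|+\|V/\delta\|\les\|F\|+\|V\|+t^{-1}\|\delta U\|+t^{2/q}\D^{1/q}.
\]
Since $\|V\|\leq t\|V/\delta\|+t^{-1}\|\delta U\|$, taking $t$ small proves \eqref{eq:Vfine}.
\end{proof}

\section{Proof of Theorem \ref{thm:heat}}\label{sec:heat}

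Let $\X=L^q(\Om,\delta^\kappa)$ with $q\geq2$ and $0\leq\kappa\leq q-2$. By Lemma \ref{lem:reg} and \eqref{eq:A}, for a large $\lam_0>0$ the resolvent $R=(\Box+\lam_0)^{-1}$ extends from $C_c^\infty$ to a bounded operator on $\X$. The extension agrees with $R$ on $\X\cap L^2$, since $C_c^\infty$ is dense in the intersection. It is injective because $(\lam_0-\Delta)RF=F$ in distributions, and its range contains $C_c^\infty$. Thus
\[
\Box_\X=R^{-1}-\lam_0
\]
is closed and densely defined on $\X$. It has the core $R(C_c^\infty)\subset C^2(\bar\Om)\cap\Dom\Box$, so Proposition \ref{prop:apriori} with $F_1=0$ holds on all of $\Dom\Box_\X$. The identity $U=R(\Box U+\lam_0U)$ also shows that
\begin{equation}\label{eq:dom}
U\in\X\cap\Dom\Box\text{ and }\Box U\in\X\quad\Longrightarrow\quad U\in\Dom\Box_\X.
\end{equation}

If $\lam_0$ is large enough, then \eqref{eq:A} gives $|\lam|\|U\|\les\|(\Box_\X+\lam)U\|$ on the connected set $\{\Rre\lam\geq0,\ |\lam|\geq\lam_0\}$. Starting from $\lam_0$ and using Neumann series, $\Box_\X+\lam$ is invertible on this set. Its inverse has norm $O(1/|\lam|)$ and agrees with $(\Box+\lam)^{-1}$ on $\X\cap L^2$. Hence $-\Box_\X$ generates an analytic semigroup that extends $e^{-s\Box}$. This gives the first estimate of the theorem on $\X$.

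Next, let $v\in C_c^\infty$ be a $(0,n-2)$-form and $\lam=\lam_0+1/s$. Lemma \ref{lem:reg} and \eqref{eq:A} with $F=0$ give $\|(\Box+\lam)^{-1}\dbar v\|\les\lam^{-1/2}\|v\|$. Applying $(\Box+\lam)e^{-s\Box}$, we get
\[
\|e^{-s\Box}\dbar v\|\les s^{-1/2}e^{Cs}\|v\|.
\]
The dual of $L^q(\Om,\delta^{q-2})$ is $L^{q'}(\Om,\delta^{q'-2})$, and $\Box$ is self-adjoint. Taking adjoints with $\kappa=0$ and $\kappa=q-2$ proves the statements for exponents at most $2$. \qed

\section{Long Time Estimates}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
By duality and the semigroup property, it is enough to prove that $e^{-s\Box}$ decays exponentially when $q\geq2$. Call $\X=L^q(\Om,\delta^\kappa)$ \emph{stable} if $\Box_\X+\lam$ is invertible whenever $\Rre\lam\geq0$. The semigroup is analytic, so it decays exponentially on a stable space.

Suppose that $(q,\kappa)$ is admissible. By interior ellipticity, $U\mapsto\delta U$ is compact from $\Dom\Box_\X$ to $\X$. Thus \eqref{eq:B} shows that $\Box_\X+\lam$ is semi-Fredholm for $\Rre\lam\geq0$. Its index is constant, and it is zero at $\lam_0$. Either injectivity or density of the range therefore implies invertibility. If $\kappa=0$, then $\X\subset L^2$, and injectivity follows from \eqref{eq:MKH}. Hence
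\begin{equation}\label{eq:stable}
L^q(\Om)\text{ is stable whenever }(q,0)\text{ is admissible.}
\end{equation}
Take $\sigma_1=\frac{q-2}{q-1}=2-q'$ and $\sigma_2=0$ in \eqref{eq:kappa}. Lemma \ref{lem:DF} then proves (b).

For (c), $R$ is compact on $L^2$, and we may choose $\lam_0$ so that it is bounded on $L^{2q}$. By Krasnosel'skii's interpolation theorem \cite{Kr60}, $R$ is compact on $L^q$. The spectrum of $\Box$ on $L^q$ thus consists of eigenvalues. They are positive because $L^q\subset L^2$.

In (a), the space need not lie in $L^2$, and we increase $q$ in steps. Fix $\ep\in(0,1)$ with $\ep<\frac\eta{1-\eta}$. For $q\geq2+\ep$, let
\[
\X_q=L^q(\Om,\delta^{q-2}),\qquad\X_q'=L^q(\Om,\delta^{q-2-\ep}).
\]
Both pairs are admissible: take $\sigma_2=0$, and $\sigma_1=0$ or $\ep/(q-1)$. By \eqref{eq:stable}, $\X'_{2+\ep}$ is stable.

Suppose that $\X_q'$ is stable, and let $q_1=q\frac{2n-2}{2n-2-\ep}$. If $F\in C_c^\infty$ and $\Rre\lam\geq0$, then $U=(\Box+\lam)^{-1}F$ lies in $\X_q'$ and satisfies $\Delta U=\lam U$ near $b\Om$. Interior estimates give $|U|\leq C\delta^{-1-(2n-2-\ep)/q}$. By the choice of $q_1$,
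\[
|U|^{q_1}\delta^{q_1-2}\leq C|U|^q\delta^{q-2-\ep},
\]
so $U\in\X_{q_1}$. By \eqref{eq:dom}, $\Box_{\X_{q_1}}+\lam$ has dense range, and $\X_{q_1}$ is stable. Injectivity passes to the smaller space $\X'_{q_1}$, which is then stable too.

By induction, $\X_q$ is stable for a sequence $q\to\infty$. The norm of $U$ in $\X_q$ is the norm of $\delta U$ in $L^q(\Om,\delta^{-2})$. Riesz--Thorin interpolation with $L^2(\Om)$ therefore gives exponential decay for every $q\geq2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:N}]
The first statement follows from $N=\int_0^\infty e^{-s\Box}\,ds$. If $\Om$ has a defining function that is plurisubharmonic on $b\Om$, then $\eta=1$ by Forn{\ae}ss and Herbig \cite{FH08}. Under either hypothesis, $N$ is therefore bounded on every $L^{q_0}$. It is also bounded on every $W^{k,2}$ by \cite{BS91,KN65}. Given $q\neq2$, choose $q_0\in(1,\infty)$ and $t\in(0,1)$ with $\frac1q=\frac{1-t}{q_0}+\frac t2$. Complex interpolation between $L^{q_0}$ and $W^{m/t,2}$ gives $W^{m,q}$. If $q<2$, then $q_0<2$, so the argument applies to $\dbar^*N$ as well.
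\end{proof}

\appendix
\section{The Worm Domain}

We prove Theorem \ref{thm:worm}. Let $\gamma=\pi/(2a)$ and
\[
\rho_0=|w|^2-2\Rre(we^{-i\log|z|^2})+\varphi(\log|z|^2).
\]
The set $K$ is the annulus $\{w=0,\ |\log|z|^2|\leq a\}$. By duality, we may assume that $q>2$.

\subsection{Boundedness}
Near $(z_0,0)\in K$, let $W=wz^{-2i}$. Choose a holomorphic function $b(z)$ with $\Rre b=e^{-2\arg z}+O(|z-z_0|^2)$. Then
\[
\tilde\rho=\frac{e^{2\arg z}\rho_0}{|1-bW/2|^2}=\frac{-2\Rre W+|W|^2\Rre b}{|1-bW/2|^2}+O_4=-2\Rre\frac{W}{1-bW/2}+O_4,
\]
so $\tilde\rho$ is as in Lemma \ref{lem:flat}. Let $|\sigma|<\tau<\gamma$, and let $f$ be a weight equal to $(-\rho_0)^\sigma\cos(\tau\log|z|^2)$ near $K$. In \eqref{eq:Lambda}, $e^{-\phi}=e^{-2\sigma\arg z}\cos(\tau\log|z|^2)$ on $\{w=0\}$. Hence on $K$,
\[
\Lambda[f]=-e^{\phi}\frac{\p^2e^{-\phi}}{\p z\p\bar z}=\frac{\tau^2-\sigma^2}{|z|^2}>0.
\]
Every $\sigma\in(-\gamma,\gamma)$ is thus admissible. If $1-\frac2q<\gamma$, take $\sigma_1=-\sigma_2=1-\frac2q$ in \eqref{eq:kappa} and apply \eqref{eq:stable}.

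\subsection{Unboundedness}
We adapt Barrett's scaling argument for the Bergman projection \cite{Ba92}; see also \cite{KP08}. Suppose that $1-\frac2q\geq\gamma$ and that $N$ is bounded on $L^q$. Note that $\gamma<1$.

Let $v=\chi(z)(1+w)^{-2}$, where $\chi\geq0$ is a bump function supported very near $z=1$. Set $v_\ep(z,w)=v(z,w/\ep)$. Both $v_\ep$ and $\dbar v_\ep$ have $L^q$ norm $O(\ep^{2/q})$. Write $N\dbar v_\ep=u_1\,d\bar z+u_2\,d\bar w$. By \eqref{eq:dom}, the estimate \eqref{eq:A} applies to this form with $\lam=0$.

Let $\Gamma_c=\{|\log|z|^2|<c,\ |\arg w|<c\}$ with $c$ small. On $\Gamma_{2c}\cap\{|w|<2c\}$, we have $\delta\sim|w|$, $|\p_z\rho_0|\les|w|$, and $|\p_w\rho_0|\sim1$. It follows from \eqref{eq:A} that $u_1$ and $u_2/w$ have $L^q$ norm $O(\ep^{2/q})$ there. The Bergman projection of $v_\ep$ is the holomorphic function $v_\ep+\p_zu_1+\p_wu_2$. Average it against smooth radial bumps on bidiscs of radii comparable to $1$ and $|w|$, and integrate by parts. This shows that its $L^q$ norm on $\Gamma_c\cap\{|w|<c\}$ is $O(\ep^{2/q})$.

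Now dilate $w$ by $1/\ep$. The domains tend to
\[
D=\{|\log|z|^2|<a,\ \Rre(we^{-i\log|z|^2})>0\},
\]
and their Bergman projections converge weakly to the Bergman projection $P_D$ \cite{Ba92}. Therefore $P_Dv\in L^q(\Gamma_c)$. The same is true of its Fourier component of the form $z^{-1}G(w)$.

Write $G(w)=\int_\R m(\xi)w^{-1+i\xi}\,d\xi$. By Plancherel's theorem, the squared $L^2(D)$ norm of a function $z^{-1}G$ of this form is a constant times $\int|m|^2S\,d\xi$, where $S(\xi)=\xi^{-2}\sinh(\pi\xi)\sinh(2a\xi)$. For the projection of $v$, this means that $m$ is a nonzero constant times $A/S$, where
\[
A(\xi)=\int_Dv\,\bar z^{-1}\bar w^{-1-i\xi}.
\]
$A$ is holomorphic for $|\Imm\xi|<1$. Since $\int_{\Rre w>0}(1+w)^{-2}\bar w^{-1-\gamma}=\pi$, we have $A(-i\gamma)\neq0$ if the support of $\chi$ is small. Thus $m$ has a pole at $-i\gamma$.

On the other hand, $e^tG(e^t)\in L^2(\R)$, and the $L^q$ bound gives $e^tG(e^t)=o(e^{(1-2/q)t})=o(e^{\gamma t})$ as $t\to-\infty$. Consequently,
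\[
m(-iy)=\frac1{2\pi}\int_\R e^tG(e^t)e^{-yt}\,dt=o\Big(\frac1{\gamma-y}\Big)\qquad\text{as }y\uparrow\gamma,
\]
which contradicts the pole. \qed

\section{Forms of Lower Degree}

We prove Theorem \ref{thm:lower}. The obstruction is the function $1/z$ on a long annulus, whose $L^2$ mass is spread over all scales while its $L^q$ mass is not. This mechanism is familiar for the Bergman projection from Barrett \cite{Ba84}.

Use coordinates $(z,\zeta,w)\in\C\times\C^{n-2}\times\C$. Let $\mathcal M$ be the set of pairs $(p,\psi)$ of smooth radial plurisubharmonic functions on $\C$ and $\C^{n-2}$ that vanish to infinite order at the origin. It is a complete metric space in the $C^\infty$ topology. Fix a smooth convex increasing function $\chi$ that vanishes exactly on $(-\infty,2]$. Each pair defines a smooth bounded domain with a plurisubharmonic defining function:
\[
\Om=\{|w|^2e^{2p(z)+2\psi(\zeta)}+\chi(|z|^2+|\zeta|^2)<1\}.
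\]
For a $(0,k)$-form $f$, let
\[
\|f\|_-=\inf\Big\{\Big\|f-\sum_l\p_lg_l\Big\|_{L^2}+\sum_l\|g_l\|_{L^2}:g_l\in C_c^\infty(\Om)\Big\}.
\]
By \eqref{eq:MKH}, $\|N_k^{1/2}f\|_{L^2}\les\|f\|_-$. Let $\mathcal M_j$ be the set of pairs for which there are $(0,k)$-forms $u,f_1,f_2\in C^\infty(\bar\Om)$ with $u\in\Dom\dbar^*$, $\|u\|_{L^2}=1$, and
\begin{equation}\label{eq:Mj}
\|f_1-u\|_-+\|f_2-u\|_-+\|f_1\|_{L^q}\|f_2\|_{L^{q'}}<e^{-j(1+Q(u))},\qquad q=2+\tfrac1j.
\end{equation}

\begin{lem}
$\mathcal M_j$ is open and dense in $\mathcal M$.
\end{lem}

\begin{proof}
Extend the three forms smoothly. After a small change of the pair, a $C^1$-small correction of $u$ restores the boundary condition and the normalization. The same $g_l$ can be used, so $\mathcal M_j$ is open.

For density, regard $p$ and $\psi$ as convex functions of $\log|z|$ and $\log|\zeta|$. Cutting off their second derivatives near $-\infty$ changes them by an arbitrarily small amount in $\mathcal M$. We may thus assume that they vanish for $|z|,|\zeta|\leq b$, where $0<b<1$.

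Let $t=\log|z|$. Fix a smooth convex $h_0$ with $h_0(t)=\max\{t,0\}$ for $|t|\geq1$. For large $J$ and an integer $m\geq J^2$, set $h(t)=h_0(t+J)$ and replace $p$ by $p+h/m$. For fixed $J$, this change tends to $0$ as $m\to\infty$. Over $\{|z|,|\zeta|<b\}$, the domain is $\{|w|<e^{-h/m}\}$.

Fix a nonzero $\beta\in C_c^\infty(\{|\zeta|<b\})$, and let $u_0=w^{m-1}\beta(\zeta)\,d\bar\zeta_1\wedge\dots\wedge d\bar\zeta_k$. For $\alpha(t)$ supported in $\{t<\log b\}$, integration in $w$ gives
\begin{equation}\label{eq:norms}
\|\alpha u_0\|_{L^r}^r\sim\frac1m\int_\R|\alpha|^re^{2t-rh(t)}\,dt,\qquad r=2,q,q'.
\end{equation}
Here and below, the constants are independent of $J$ and $m$. Fix a smooth $\alpha_0$ of this kind with $0\leq\alpha_0\leq1$ and $\alpha_0=1$ near $-\infty$. Set $M=\|\alpha_0u_0\|_{L^2}$ and $u=\alpha_0u_0/M$. Then $M^2\sim Je^{-2J}/m$. The defining function does not depend on $\zeta$ over the support of $u$, so $u\in\Dom\dbar^*$. In $\dbar u$ and $\dbar^*u$, only $\alpha_0\beta$ is differentiated, so $Q(u)\les1$.

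Let $d(t)=e^{2(t+J)-2h(t)}$. It is at most $1$, and it equals $1$ for $t\geq1-J$. For $i=1,2$, let $\alpha_i$ be a bump of unit width centered at $-iJ/3$ with $\int\alpha_id=\int\alpha_0d$. Its height is comparable to $J$. Set $f_i=\alpha_iu_0/M$. By \eqref{eq:norms},
\[
\|f_1\|_{L^q}\|f_2\|_{L^{q'}}\les Je^{-(1-2/q)J/3}.
\]
Next, let $\gamma_i(t)=\frac2{d(t)}\int_{-\infty}^t(\alpha_i-\alpha_0)d$. This function is constant near $-\infty$, vanishes for $t\geq\log b$, and satisfies $|\gamma_i|\les\min\{J,1+|t|\}$. A direct computation gives
\[
(\alpha_i-\alpha_0)u_0=\p_z(z\gamma_iu_0)-\p_w\Big(\frac{h'}mw\gamma_iu_0\Big).
\]
The field $z\p_z-\frac{h'}mw\p_w$ is tangent to $b\Om$. We can therefore cut off the two forms in parentheses near $b\Om$ with an arbitrarily small $L^2$ error in this identity. By \eqref{eq:norms}, they have $L^2$ norm $O(MJ^{-1/2})$. Thus $\|f_i-u\|_-\les J^{-1/2}$, and \eqref{eq:Mj} holds for large $J$ and all $m\geq J^2$.
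\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Baire's theorem, there is a pair in $\bigcap_j\mathcal M_j$ for which $p$ and $\psi$ are strictly plurisubharmonic away from the origin. Then $b\Om$ is strongly pseudoconvex off $\{z=0\}\cup\{\zeta=0\}$. Its slices by $\{z=0\}$ and $\{\zeta=0\}$ are strongly pseudoconvex off the circle where $z=0$ and $\zeta=0$. So $b\Om$ is weakly regular in the sense of Catlin, and $N_k$ is compact \cite{Ca84}.

Let $S$ be $N_k$ or $e^{-s\Box_k}$. Take the forms from \eqref{eq:Mj}, and let $\ep$ be the right side of that inequality. Since $0\leq S\leq CN_k$, we have $|(Sf_1,f_2)-(Su,u)|\leq C\ep$. Jensen's inequality for the spectral measure of $u$ gives $(Su,u)\geq e^{-C(1+Q(u))}$. The constants do not depend on $j$. For large $j$, the norm of $S$ on $L^{2+1/j}$ is therefore at least $\frac12e^{j-C}$. If $S$ were bounded on some $L^q$ with $q\neq2$, then duality and interpolation would bound these norms uniformly, a contradiction.
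\end{proof}

\end{document}
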